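\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem*{Rmk}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\wM}{\widetilde M}

\title{Non-reflexive knots in every dimension by twist spinning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge 3$ we construct infinitely many pairs of smooth $n$--knots in $S^{n+2}$ which have diffeomorphic exteriors but are not equivalent, even topologically. Such pairs were known only for $2\le n\le 6$ and for $n\equiv 3,4\pmod 8$. It follows that $n=1$ is the only dimension in which knots are determined by their complements. The construction applies the gluing of Kim's twist rim surgery to the mapping torus of an automorphism of a finite $2$--group. For one number of twists the finite group survives in the knot group. For another it is killed, while the obstruction to equivalence persists. In particular, for $n\ge 11$ we obtain such pairs with infinite cyclic group, and indeed with any prescribed knot group.
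\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an $n$--knot, that is, a smoothly embedded $n$--sphere in $S^{n+2}$, and let $E(K)$ be its exterior. We call two knots \emph{equivalent} if some homeomorphism of $S^{n+2}$ takes one to the other, with no condition on orientations. In \cite{GL}, Gordon and Luecke proved that a $1$--knot is determined by its exterior. For $n\ge2$, the work of Gluck \cite{Gl}, Browder \cite{B} and Lashof and Shaneson \cite{LS} shows that at most two knots share an exterior, namely $K$ and its Gluck reconstruction $K^*$. The knot is called \emph{reflexive} if these two are equivalent. It is a classical problem to find all dimensions in which non-reflexive knots exist; see \cite{EIP2} for a recent statement.

In \cite{CS}, Cappell and Shaneson found non-reflexive knots for $n=3,4$. Their knots are fibered by punctured tori, and the monodromy is an integral matrix which must satisfy a system of Diophantine equations. Gu and Jiang solved the system for $n=5,6$, but it is not known to be solvable in general (see \cite{EIP1,EIP2}). In \cite{Go}, Gordon treated $n=2$ using odd twist spun knots, and Plotnick \cite{P} extended this to fibered $2$--knots with monodromy of odd order. In \cite{S}, Suciu used frame spinning to obtain examples for all $n\equiv3,4\pmod 8$. The other dimensions, beginning with $n=7$, have remained open. In the opposite direction, Richter \cite{R}, improving on Farber \cite{F}, proved that a high-dimensional knot with group $\Z$ is reflexive if the infinite cyclic cover of its exterior is $\lfloor (n+2)/3\rfloor$--connected. We know of no earlier non-reflexive knot with group $\Z$ and $n\geq 3$.

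In \cite{K}, Kim combined the rim surgery of Fintushel and Stern \cite{FS} with Zeeman's twist spinning \cite{Z}. This twist rim surgery glues the product of a knot exterior and a circle into the complement of a surface, so that the circle factor is identified, up to sign, with the $m$th power of the meridian $\mu$. Thus $\mu^m$ becomes central. For some $m$ the group of a branched cover survives this relation \cite[Example 3.2]{K}. For other $m$ the group collapses to a cyclic one \cite[Proposition 3.3]{K}, and yet a finer invariant still detects the surgery.

Here we use both cases to attack the complement problem. In Section~\ref{sec:2} we apply Kim's gluing to any complex which resembles a knot exterior up to the middle dimension. In Section~\ref{sec:3} we build such complexes from finite abelian $2$--groups, where the Diophantine equations are replaced by a condition on binary digits, and we realize the twisted complexes by knots. The realization uses surgery only on odd-dimensional manifolds. For odd $n$ we twist first and then do surgery, and for even $n$ we reverse the order.

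In Section~\ref{sec:4} we take a twist which preserves the group. A computation of a Wu class then shows that \emph{for every $n\ge3$ there are infinitely many non-reflexive $n$--knots} (Theorem~\ref{thm:main}). With \cite{Go} and \cite{GL}, this settles the problem above.

In Section~\ref{sec:5} we take a twist which collapses the group, and we show that the obstruction is still present. As a result, \emph{for $n\ge11$ every $n$--knot group, including $\Z$, is the group of infinitely many non-reflexive $n$--knots} (Corollary~\ref{cor:Z}). For large $n$ the infinite cyclic cover can be as highly connected as we like (Theorem~\ref{thm:last}). So the connectivity in the theorem of Farber and Richter cannot be replaced by a bound independent of $n$.

\section{Definitions}\label{sec:2}

Throughout the paper we fix
\[ n\ge3,\qquad N=n+1,\qquad k=\lfloor N/2\rfloor\ge 2. \]
A map is \emph{$k$--connected} if it is bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k$. Fundamental classes are taken mod $2$, and $\TT^b$ is the $b$--torus.

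The boundary of the exterior of an $n$--knot $K$ is $S^n\times S^1$. Put
\[ M(K)=E(K)\cup (D^{n+1}\times S^1). \]
This closed manifold has the homology of $S^1\times S^N$, and the inclusion $E(K)\to M(K)$ is $n$--connected.

For $z\in S^1$ let $\rho_z$ be the rotation of $\mathbb{R}^{n+1}$ by $z$ in the first two coordinates. Reglue the tube $S^n\times D^2$ to $E(K)$ by $(y,z)\mapsto(\rho_zy,z)$. This gives a knot in a homotopy sphere. After a connected sum with the inverse homotopy sphere, away from the tube, it becomes a knot $K^*$ in the standard $S^{n+2}$. In these dimensions a punctured homotopy sphere is a disk, so the sum does not change the diffeomorphism type of a connected manifold with nonempty boundary. Hence $E(K^*)$ is diffeomorphic to $E(K)$.

We will need twisting for knots and for complexes. Let $J\subset S^N$ be an $(n-1)$--knot, with knotted ball pair $(B^N,J_+)$. The exterior of $J_+$ is $E(J)$. The \emph{twist map} $\tau$ of $(B^N,J_+)$ is given by $(y,z,u)\mapsto(y,e^{2\pi iu}z,u)$ on a collar $S^{n-1}\times S^1\times[0,1]$ of $\partial E(J)$ in $E(J)$, and by the identity elsewhere.

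\begin{Def}[Zeeman \cite{Z}]\label{def:first}
For $m\ge1$, the \emph{$m$--twist spin} of $J$ is the $n$--knot
\[ (S^{n+2},J(m))=\partial(B^N,J_+)\times D^2\ \cup\ (B^N,J_+)\times_{\tau^m}S^1 . \]
\end{Def}

In the language of \cite[Lemma 2.2]{K}, passing from a knot $L$ to $L\#J(m)$ is an $m$--twist rim surgery along a trivial curve. Kim's second description of that surgery \cite[Definition 2.3]{K} involves only a gluing along a torus, so it makes sense for complexes.

\begin{Def}\label{def:second}
A \emph{model} is a connected CW complex $X$ with finite skeleta, together with an oriented circle $C\subset X$, such that the class $\mu$ of $C$ normally generates $\pi_1(X)$ and $H_i(X,C;\Z)=0$ for $i\le k$. Its \emph{$m$--twist} is
\[ X(m)=(X\times S^1)\cup_{C\times S^1}V . \]
Here $V$ is a solid torus whose meridian disk is attached along $s-m\mu$, and $s$ is the class of the factor $S^1$. We regard $C=C\times\{1\}$ as a circle in $X(m)$.
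\end{Def}

A map from some $M(K)$ to a model is always required to take the meridian to $\mu$. The next lemma compares the two definitions, in the manner of \cite[Lemma 2.4]{K}.

\begin{Lemma}\label{lem:compare}
Let $J$ be an $(n-1)$--knot and $g\colon M(J)\to X$ a $k$--connected map to a model. Then there is a $k$--connected map $M(J(m))\to X(m)$ which takes the fundamental class to the image of $g_*[M(J)]\times[S^1]$.
\end{Lemma}

\begin{proof}
Write $\partial E(J)=(D_-\cup D_+)\times S^1$, where $D_\pm$ are hemispheres of $S^{n-1}$ and $D_-\times S^1$ lies in $\partial B^N$. The exterior of $J(m)$ is the union of $E(J)\times_{\tau^m}S^1$ and $D_-\times S^1\times D^2$. Adding $D_+\times S^1\times D^2$ gives $M(J(m))$.

On $E(J)$ the map $\tau^m$ is isotopic to the identity, by an isotopy which rotates the boundary meridians $m$ times. This identifies $E(J)\times_{\tau^m}S^1$ with $E(J)\times S^1$. For a suitable orientation of the last factor we get
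\[ M(J(m))=(E(J)\times S^1)\cup_{S^{n-1}\times S^1\times S^1}(S^{n-1}\times V), \]
with $V$ attached as in Definition~\ref{def:second}.

After a homotopy, $g$ is the projection to $C$ on $D^n\times S^1$. Use $g\times\mathrm{id}$ on the first piece and the projection to $V$ on the second. Since $k\le n-1$, the maps on the two pieces and on their intersection are $k$--connected. Hence so is the map on the union. The claim about fundamental classes follows from
\[ H_{N+1}(X(m))\cong H_{N+1}(X(m),V)\cong H_{N+1}(X\times S^1,C\times S^1).\qedhere \]
\end{proof}

We write $X^m$ for the $m$--fold cyclic cover of $X$, and $C^m$ for the circle over $C$. The first part of the following lemma is the counterpart of \cite[Lemma 3.1]{K}, and the second is the counterpart of Zeeman's fibering theorem.

\begin{Lemma}\label{lem:twist}
Let $X$ be a model.
\begin{enumerate}
\item $X(m)$ is a model, and $\pi_1(X(m))$ is obtained from $\pi_1(X)$ by making $\mu^m$ central.
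\item The infinite cyclic cover of $X(m)$ is homotopy equivalent to $X^m\cup_{C^m}D^2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By van Kampen's theorem, $\pi_1(X(m))$ is $\pi_1(X)\times\langle s\rangle$ modulo the relation $s=\mu^m$. The inclusion $C\to V$ is a homotopy equivalence, so $H_*(X(m),C)\cong H_*(X\times S^1,C\times S^1)$. This proves (1).

The $m$--fold cyclic cover of $X(m)$ is $X^m\times S^1$ with a solid torus attached along $s-[C^m]$. Lift a retraction $X\to C$ to $\chi\colon X^m\to C^m=S^1$. The shear $(x,z)\mapsto(x,\chi(x)z)$ takes $s-[C^m]$ to $-[C^m]$. So it identifies the cover with $(X^m\cup D^2)\times S^1$, and the infinite cyclic cover is obtained by unwinding the last factor.
\end{proof}

\section{Homotopy types}\label{sec:3}

We now construct knots with a prescribed homotopy type below the middle dimension and a prescribed fundamental class. The method descends from Kervaire's realization of knot groups \cite{Ke}; for homology spheres compare Hausmann and Vogel \cite{HV}. We use three standard results about closed manifolds of dimension $2k+1\ge5$.
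\begin{enumerate}
\item[(a)] A map from a stably framed manifold to a connected complex with finite skeleta is framed bordant to a $k$--connected map \cite[Theorem 1.2]{W}.
\item[(b)] A $(k-1)$--connected stably parallelizable manifold can be turned into a homotopy sphere by finitely many surgeries on $k$--spheres \cite[Theorem 6.6 and its proof]{KM}.
\item[(c)] Homotopic embeddings of $S^k$ in a simply connected manifold are isotopic \cite{H}.
\end{enumerate}

\begin{Lemma}\label{lem:surgery}
Let $P$ be a closed stably parallelizable $(2k+1)$--manifold with a map to a model $X$. Then there are a $(2k-1)$--knot $K$ and a $k$--connected map $g\colon M(K)\to X$ such that $g_*[M(K)]$ is the image of $[P]$.
\end{Lemma}

\begin{proof}
Note that $H_1(X)=\Z$ and $H_i(X)=0$ for $2\le i\le k$. By (a), replace $P$ by a stably framed manifold $M$ with a $k$--connected map $g\colon M\to X$. Represent $\mu$ by an embedded circle $\gamma\subset M$ with exterior $E$. Let $M'=E\cup (S^{2k-1}\times D^2)$ be the result of framed surgery on $\gamma$. It is simply connected because $\mu$ normally generates $\pi_1(E)=\pi_1(X)$. Since $\gamma$ generates $H_1(M)=\Z$, the inclusions give
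\[ H_i(M')\cong H_i(E)\cong H_i(M)\qquad(2\le i\le k). \]
So $M'$ is $(k-1)$--connected, and (b) provides a sequence of surgeries on $M'$.

Let $\lambda\in\pi_k(M')\cong H_k(M)$ be the class of the first surgery sphere. The map $H_{k+1}(X,M)\to H_k(M)$ is onto because $H_k(X)=0$. The map $\pi_{k+1}(X,M)\to H_{k+1}(X,M)$ is onto by the relative Hurewicz theorem. Thus $\lambda$ is represented by a sphere in $M$ which is null-homotopic in $X$. By general position we can embed it in $E$, and by (c) we may take it to be the surgery sphere.

Perform this surgery on $E$, and hence on both $M$ and $M'$. The map $g$ extends over the trace of the surgery on $M$. The trace is obtained from either end by attaching a $(k+1)$--cell, so the new map to $X$ is again $k$--connected. It represents the same homology class. We can therefore repeat the argument for each surgery of the sequence.

At the end $M'$ is a homotopy sphere. A connected sum with its inverse inside $E$ makes it standard and does not change the homeomorphism type of $M$. Take $K=S^{2k-1}\times\{0\}$.
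\end{proof}

Next we describe our models. Let $\F$ be the field with $2^q$ elements and $\zeta$ a generator of $\F^*$. From now on cohomology has coefficients in $\F$ unless stated otherwise. Steenrod squares are extended $\F$--linearly from $\F_2$. They satisfy the Cartan formula, and $\Sq^ja=0$ for $j>\deg a$.

Let $O_e$ be the Galois ring of characteristic $2^e$ with residue field $\F$. Its additive group is $(\Z/2^e)^q$, and $\zeta$ lifts uniquely to a unit of order $2^q-1$ in $O_e$. Given a finite index set $I$ and integers $e_v\ge1$ and $w_v$ for $v\in I$, put
\[ A=\bigoplus_{v\in I}O_{e_v},\qquad T\bigl((a_v)_v\bigr)=(\zeta^{w_v}a_v)_v . \]
Let $X$ be the mapping torus of $T$ on the bar construction $BA$, and let $C$ be the circle through the base point. Then $\pi_1(X)=A\rtimes\Z$.

An eigenvector of $T^*$ with eigenvalue $\zeta^u$ is said to have \emph{weight} $u\in\Z/(2^q-1)$. Writing $\bar a_v\in\F$ for the residue of $a_v$, define
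\[ x_{v,j}\in H^1(A)=\mathrm{Hom}(A,\F),\qquad x_{v,j}(a)=\bar a_v^{\,2^j}\qquad(j\in\Z/q). \]
This class has weight $2^jw_v$. Recall the cohomology of the summand $O_{e_v}$. If $e_v=1$, it is the polynomial algebra on the $x_{v,j}$. If $e_v\ge2$, then $\Sq^1x_{v,j}=0$, and it is the exterior algebra on the $x_{v,j}$ tensored with the polynomial algebra on their $e_v$th order Bocksteins. These Bocksteins have degree $2$ and the same weights.

By a \emph{sum of length $l$} we mean an expression $2^{a_1}w_{v_1}+\dots+2^{a_l}w_{v_l}$ with all $a_i\ge0$, where indices may be repeated. So $H^i(A)$, for $i>0$, is spanned by monomials whose weights are sums of length between $1$ and $i$.

\begin{Lemma}\label{lem:acyclic}
Let $T'$ be a power of $T$ which does not have the eigenvalue $1$ on $H^i(A)$ for $0<i\le l$. Then $T'-1$ is bijective on $H_i(A;\Z)$ for $0<i\le l$. The integral homology of the mapping torus of $T'$, relative to its base circle, vanishes in degrees at most $l$.
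\end{Lemma}

\begin{proof}
By duality $T'-1$ is bijective on $H_i(A;\F_2)$, and hence on the invariant subspace $H_i(A;\Z)\otimes\F_2$. Since $H_i(A;\Z)$ is a finite $2$--group, $T'-1$ is onto, and so bijective, on that group. Now apply the Wang sequence.
\end{proof}

\begin{Prop}\label{prop:realize}
Suppose that no sum of length between $1$ and $k$ is divisible by $2^q-1$. Let $Q$ be a closed parallelizable $N$--manifold, possibly disconnected, with a map to $BA\subset X$. Then for every $m\ge 1$ there are an $n$--knot $K$ and a $k$--connected map $g\colon M(K)\to X(m)$ with
\begin{equation}\label{eq:class}
g_*[M(K)]=[Q\times S^1]\in H_{N+1}(X(m);\F_2).
\end{equation}
If $n$ is even, then $K$ is an $m$--twist spin.
\end{Prop}

\begin{proof}
By Lemma~\ref{lem:acyclic} we have $H_i(X,C;\Z)=0$ for $i\le k$ and $(T-1)A=A$. So $X$ is a model, and by Lemma~\ref{lem:twist} so is $X(m)$. If $n$ is odd, then $N+1=2k+1$, and we apply Lemma~\ref{lem:surgery} to $Q\times S^1\to X(m)$. If $n$ is even, then $N=2k+1$. In this case we apply Lemma~\ref{lem:surgery} to $Q\to X$ and then use Lemma~\ref{lem:compare}.
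\end{proof}

Assume now that $m$ divides $2^q-1$; in particular $m$ is odd. Let $Z$ be the $m$--fold cyclic cover of $X(m)$. Since $T^{2^q-1}=1$, we have $X^{2^q-1}=BA\times S^1$. A generator $t$ of the deck group acts on this product by $T$ and a rotation. Consider the $t$--equivariant map
\[ \psi\colon BA\times S^1\times S^1=X^{2^q-1}\times S^1\longrightarrow X^m\times S^1\subset Z . \]
The cohomology of its source is $\HH=H^*(A)\otimes\Lambda(\vartheta,\sigma)$, where $\vartheta$ and $\sigma$ come from the first and second circles. We write an element of $\HH$ as $a=a_0+a_\vartheta\vartheta+a_\sigma\sigma+a_{\vartheta\sigma}\vartheta\sigma$, with coefficients in $H^*(A)$. The map $a\mapsto a_\sigma$ commutes with Steenrod squares.

On any of our cyclic covers, the eigenspace of $t^*$ for $\zeta^u$ is called the weight space of weight $u$ and is indicated by a subscript. Weights add under products and are preserved by Steenrod squares. On the $m$--fold cover of a model or of a manifold $M(K)$, the generator of $H^1(\,\cdot\,;\Z)$ pulls back to $m$ times an integral class. We denote the mod $2$ reduction of that class by $\theta$. It has weight $0$, and on $Z$ it satisfies $(\psi^*\theta)_\sigma=1$.

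\begin{Lemma}\label{lem:cover}
\begin{enumerate}
\item If $u\ne0$ and $mu=0$ in $\Z/(2^q-1)$, then $\psi^*\colon H^*(Z)_u\to\HH_u$ is an isomorphism.
\item Let $g\colon M(K)\to X(m)$ be any map satisfying \eqref{eq:class}, and let $\tilde g\colon\wM\to Z$ be its lift to the $m$--fold covers. Classes of nonzero weight in $H^{N+1}(\wM)$ vanish, and for $c\in H^{N+1}(Z)_0$ we have
\[ \langle\tilde g^*c,[\wM]\rangle=\langle(\psi^*c)_\sigma,[Q]\rangle . \]
\end{enumerate}
\end{Lemma}

\begin{proof}
The pair $(Z,X^m\times S^1)$ has the cohomology of a solid torus relative to its boundary, and $t$ acts trivially on this. So restriction to $X^m\times S^1$ is an isomorphism in nonzero weights. The cover $X^{2^q-1}\to X^m$ has odd degree, so it identifies $H^*(X^m\times S^1)$ with the part of $\HH$ fixed by $t^m$. This gives (1).

The first claim of (2) holds because $t$ fixes $[\wM]$. The class $\tilde g_*[\wM]$ is the transfer of $[Q\times S^1]$, that is, the sum of the $m$ translates of $\psi_*[Q\times\mathrm{pt}\times S^1]$. A class of weight $0$ takes the same value on each translate, and $m$ is odd.
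\end{proof}

\section{Homeomorphism types}\label{sec:4}

We turn to the comparison of the pairs $(S^{n+2},K)$ and $(S^{n+2},K^*)$. As in \cite{CS} and \cite{Go}, a homeomorphism between them gives a homeomorphism of $M(K)$ which changes the framing of the meridian. As in \cite{Go} and \cite{P}, the change persists in covers of odd degree. We will measure it by a Wu class, so no assumption on the universal cover is needed.

We use the theorem of Kirby and Siebenmann \cite{KS} that a locally flat submanifold of codimension two, in a manifold of dimension other than four, has a normal bundle which is unique up to ambient isotopy. The structure group may be taken to be $O(2)$.

\begin{Lemma}\label{lem:wu}
Let $K$ be a reflexive $n$--knot, let $m$ divide $2^q-1$, and let $\wM$ be the $m$--fold cyclic cover of $M(K)$. Suppose that $H^i(\wM)_u\ne0$ and $H^i(\wM)_{-u}=0$ for some $i$ and $u$. Then there is a closed topological manifold $W$ which fibers over the circle, with fiber $\iota\colon\wM\to W$, such that:
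\begin{enumerate}
\item every one-dimensional weight space $H^j(\wM)_{u'}$ lies in the image of $\iota^*$;
\item $\langle\Sq^2\omega,[W]\rangle=\langle\theta\cdot\iota^*\omega,[\wM]\rangle$ for all $\omega\in H^N(W)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \cite{KS}, an equivalence from $K$ to $K^*$ can be taken to be an $O(2)$--bundle map on the tubes. Every map $S^n\to O(2)$ is null-homotopic. So we may assume that this bundle map is $(y,z)\mapsto(h(y),z)$ or $(y,z)\mapsto(h(y),\bar z)$, for a homeomorphism $h$ of $S^n$. The equivalence then restricts to a homeomorphism of $E(K)$ which is given on the boundary by
\[ (y,z)\longmapsto(\rho_{z^\varepsilon}h(y),z^\varepsilon),\qquad\varepsilon=\pm1 . \]
Extend $h$ radially over $D^{n+1}$. The same formula now extends this map to a homeomorphism $f$ of $M(K)$. A lift $\tilde f$ to $\wM$ satisfies $\tilde ft=t^\varepsilon\tilde f$. If $\varepsilon=-1$, it interchanges the weights $u$ and $-u$, contrary to the hypothesis. So $\varepsilon=1$.

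Let $W_0$ be the mapping torus of $f$. It contains the mapping torus of $f$ on $D^{n+1}\times S^1$, which is a disk bundle over $\TT^2$ with clutching maps $\rho_zh$. The map $h$ is homotopic to the identity or to the reflection in the last coordinate. So the boundary sphere bundle is fiber homotopy equivalent to that of the sum of a plane bundle of Euler number $\pm1$, a line bundle and a trivial bundle. This sum has $w_2\ne0$, so $\Sq^2$ is nonzero on the Thom class. The collapse of $W_0$ onto the Thom space has degree one mod $2$. Hence $\Sq^2\colon H^N(W_0;\F_2)\to H^{N+2}(W_0;\F_2)$ is nonzero. In other words, the Wu class $v_2(W_0)$ is nonzero.

Since $H^2(M(K);\F_2)=0$, the Wang sequence shows that $H^2(W_0;\F_2)$ is spanned by $\varphi\theta_0$. Here $\varphi$ is dual to the fiber and $\theta_0$ extends the generator of $H^1(M(K);\F_2)$. Therefore $v_2(W_0)=\varphi\theta_0$.

Choose an odd number $a$ such that $\tilde f^a$ acts on the finite group $H^*(\wM)$ with order a power of $2$. Let $W$ be the mapping torus of $\tilde f^a$. This map preserves weights. On a one-dimensional weight space it acts by an element of $\F^*$ of $2$--power order, and so trivially. The Wang sequence gives (1).

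Finally, $W$ is a finite cover of $W_0$, so $v_2(W)$ is the pullback of $\varphi\theta_0$. As $a$ is odd, the pullback of $\varphi$ is dual to the fiber $\wM$. As $m$ is odd, the pullback of $\theta_0$ restricts to $\theta$ on $\wM$. This gives (2).
\end{proof}

Let $\iota_!\colon H^j(\wM)\to H^{j+1}(W)$ be the coboundary in the Wang sequence. It commutes with Steenrod squares, its image is $\ker\iota^*$, and
\[ \iota_!(a)\cdot\omega=\iota_!(a\cdot\iota^*\omega),\qquad\langle\iota_!a,[W]\rangle=\langle a,[\wM]\rangle . \]
In particular,
\begin{equation}\label{eq:square}
\text{the product of any two classes in $\ker\iota^*$ is zero.}
\end{equation}

We also need an elementary fact. It lies behind Quillen's vanishing theorem for the cohomology of finite linear groups \cite{Q}, and behind the fact that primitive polynomials satisfy the Cappell--Shaneson conditions mod $2$ \cite[Section 3]{EIP1}.

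\begin{Lemma}\label{lem:digits}
A nonempty sum of fewer than $r$ powers of $2$ is not divisible by $2^r-1$.
\end{Lemma}

\begin{proof}
Reduce the exponents mod $r$ and merge equal terms, and repeat as long as possible. This ends with a sum over a nonempty proper subset of $\{1,2,\dots,2^{r-1}\}$. Such a sum lies strictly between $0$ and $2^r-1$.
\end{proof}

\begin{Thm}\label{thm:main}
For every $n\ge3$ and $e\ge2$ there is an $n$--knot $K$, with group $(\Z/2^e)^{n+1}\rtimes\Z$, such that $K$ and $K^*$ have diffeomorphic exteriors but no homeomorphism of $S^{n+2}$ takes $K$ to $K^*$. If $n$ is even, then $K$ is a $(2^{n+1}-1)$--twist spin.
\end{Thm}

\begin{proof}
Take $q=N$, $A=O_e$, $T=\zeta$ and $m=2^N-1$. So there is a single index, with $w_v=1$, and we write $x_j$ for $x_{v,j}$. Let $Q=\TT^N$, mapped to $BA$ by a basis of $A\cong(\Z/2^e)^N$. This map is an isomorphism on $H^1$, and $x_0,\dots,x_{N-1}$ is a basis of $H^1(A)$. Hence
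\[ \langle x_0\cdots x_{N-1},[Q]\rangle\ne0 . \]
By Lemma~\ref{lem:digits}, Proposition~\ref{prop:realize} applies and gives $K$ and $g$. As $\mu^m$ is already central in $A\rtimes\Z$, Lemma~\ref{lem:twist} shows that this is the group of $K$.

By Lemma~\ref{lem:cover}(1), each $x_j$ comes from a unique class of weight $2^j$ on $Z$, and $\Sq^1$ vanishes on that class. We call its pullback to $\wM$ again $x_j$. Since $k\ge2$, the map $\tilde g^*$ is an isomorphism on $H^1$. The weights $2^j$ are distinct, so $x_j$ spans $H^1(\wM)_{2^j}$. Moreover $H^1(\wM)_{-1}=0$, because no $1+2^j$ is divisible by $2^N-1$.

Suppose that $K$ is reflexive, and let $W$ be as in Lemma~\ref{lem:wu}. Each $x_j$ extends to a class $\hat x_j\in H^1(W)$, and $\Sq^1\hat x_j\in\ker\iota^*$. Put $\omega=\hat x_0\cdots\hat x_{N-1}$. The Cartan formula and \eqref{eq:square} give
\[ \Sq^2\omega=\sum_{i<j}\Sq^1\hat x_i\cdot\Sq^1\hat x_j\prod_{l\ne i,j}\hat x_l=0 . \]
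On the other hand, $\theta x_0\cdots x_{N-1}$ has weight $1+2+\dots+2^{N-1}=0$. So Lemmas~\ref{lem:wu}(2) and \ref{lem:cover}(2) give
\[ \langle\Sq^2\omega,[W]\rangle=\langle\theta x_0\cdots x_{N-1},[\wM]\rangle=\langle x_0\cdots x_{N-1},[Q]\rangle\ne0 . \]
This contradiction shows that $K$ is not reflexive.
\end{proof}

The commutator subgroup of the group of $K$ has order $2^{eN}$, so different values of $e$ give different pairs. Adding the case $n=2$ from \cite{Go} and the case $n=1$ from \cite{GL}, we have:

\begin{Cor}
Inequivalent $n$--knots with diffeomorphic exteriors exist if and only if $n\ge2$.
\end{Cor}

\begin{Rmk}
Our knots are not fibered by punctured tori. The theorem does not decide whether Cappell--Shaneson matrices exist in every dimension.
\end{Rmk}

\section{Knot groups}\label{sec:5}

In this section we choose $m$ so that $T^m-1$ is invertible on $A$. Making $\mu^m$ central then kills $A$, just as the twist collapses the group in \cite[Proposition 3.3]{K}. The classes $x_{v,j}$ disappear from $Z$, but suitable products of them remain. We will arrange enough relations among these products to repeat the argument of Theorem~\ref{thm:main}.

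Fix $r\ge2$, put $d=r^2-1$ and $\ell=N-d-1$, and assume that
\[ N\ge(r+1)(3r-2)=r+1+3d . \]
Since $d\ge r+1$, this implies
\begin{equation}\label{eq:ineq}
k>r+d,\qquad \ell\ge k,\qquad \ell\ge r+2d\ge 3r+1 .
\end{equation}
Every integer which is at least $r(r-1)$ is a sum of terms equal to $r$ or $r+1$. Write $N=b_1+\dots+b_p$ in this way, and put $d_i=(r-1)b_i$. Then $p\ge2$ and $b_i\le d_i\le d$. Let the index set $I$ be the disjoint union of sets $B_i$, $P_i$ and $R_i$ for $1\le i\le p$, with
\[ |B_i|=b_i,\qquad|P_i|=d_i,\qquad|R_i|=N-b_i-2d_i\ge d_i . \]
Partition $B_i\cup P_i$ into sets $G_v$ of size $r$, one for each $v\in B_i$, with $G_v\cap B_i=\{v\}$. Since $|R_i|\ge r(r-1)$, we can also partition $R_i$ into parts of size $r$ or $r+1$. The sets $B_i$, $P_i$, $G_v$ and the parts of the $R_i$ will be called \emph{blocks}. Every block has at most $d$ elements. Finally put
\[ S_0=B_1\cup\dots\cup B_p,\qquad S_i=B_i\cup P_i\cup R_i\quad(1\le i\le p). \]
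For $\beta\subset I$ we write $w_\beta=\sum_{v\in\beta}w_v$.

\begin{Lemma}\label{lem:weights}
There are integers $w_v$, for $v\in I$, with the following properties.
\begin{enumerate}
\item Modulo $2^r-1$, each $w_v$ is a power of $2$, and $w_\beta\equiv0$ for each block $\beta$.
\item $w_{S_i}=0$ for $0\le i\le p$.
\item Let $q$ be sufficiently large. Suppose that two sums, of total length at most $\ell$, are congruent mod $2^q-1$; the empty sum is allowed. Then the same indices occur in both, and for each index $v$ the two total coefficients of $w_v$ are congruent mod $2^q-1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Give each $B_i$ and each part of $R_i$ the residues $1,2,\dots,2^{r-1}$, replacing $2$ by $1,1$ if the set has $r+1$ elements. Give $G_v-\{v\}$ the $r-1$ members of the list $1,2,\dots,2^{r-1}$ other than the residue of $v$. Then (1) holds; for $P_i$ it follows by subtracting $w_{B_i}$ from $\sum_{v\in B_i}w_{G_v}$. Lift the residues to integers. By changing one lift in $S_0$, and then one in each $R_i$, we get a vector $w^0\in\Z^I$ which satisfies (1) and (2).

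Let $U\subset\Z^I$ be the lattice of solutions of (2), and let $\nu$ be its rank. We claim that a nonzero rational combination of the indicator vectors of $S_0,\dots,S_p$ has more than $\ell$ nonzero entries. If the coefficient of $S_0$ is zero, this holds because the other $S_i$ are disjoint and have $N-d_i>\ell$ elements. Otherwise the support contains $B_i$ or $P_i$ for each $i$, and so has at least $N$ elements. It follows that a nonzero vector with at most $\ell$ nonzero entries is not orthogonal to $U$.

Call $c\in\Z^I$ \emph{short} if it is a sum of at most $\ell$ terms, each of which is $\pm2^a$ times a standard basis vector, with $a\ge0$. We look for $w\in w^0+(2^r-1)U$ with $c\cdot w\ne0$ for every nonzero short $c$. Fix a basis of $U$, and consider the $(2\eta+1)^\nu$ candidates $w^0+(2^r-1)w'$ for which the coordinates of $w'$ lie in $[-\eta,\eta]$.

Suppose that a candidate $w$ fails. Choose a nonzero short $c$ with $c\cdot w=0$ and with as few terms as possible. We may assume that its smallest exponent is $0$. Suppose that two consecutive exponents $a<a'$ satisfy $2^{a'-a}>\ell\max_v|w_v|$. The contribution to $c\cdot w$ of the terms with exponent at most $a$ is then divisible by $2^{a'}$ and smaller than $2^{a'}$ in absolute value. So it vanishes, and so does the contribution of the other terms. One of these two parts of $c$ is nonzero, contrary to minimality. Hence all the exponents of $c$ are $O(\log\eta)$.

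There are $O((\log\eta)^\ell)$ such vectors $c$. None is orthogonal to $U$, so each excludes at most $(2\eta+1)^{\nu-1}$ candidates. For large $\eta$ some candidate $w$ remains. We fix it; it satisfies (1) and (2).

In a congruence as in (3), the exponents matter only mod $q$, and there are at most $\ell$ of them. After multiplying both sides by a power of $2$, we can take all exponents in $[0,q-q/\ell]$. The difference of the two sides is then $c\cdot w$ for a short $c$, and
\[ |c\cdot w|\le\ell\max_v|w_v|\cdot2^{q-q/\ell}<2^q-1 \]
for large $q$. Thus $c\cdot w=0$, and so $c=0$. This proves (3).
\end{proof}

Let $q$ be a large multiple of $r$, and set
\[ m=\frac{2^q-1}{2^r-1},\qquad e_v=2\ \text{ for }v\in S_0,\qquad e_v=1\ \text{ for }v\notin S_0 . \]
These data define $A$, $T$ and $X$. Write $x_v=x_{v,0}$ and $x_\beta=\prod_{v\in\beta}x_v$. Let $1_v\in A$ be the unit element of the summand with index $v$.

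Let $Q$ be the disjoint union of the parallelizable $N$--manifolds
\[ Q_0=\TT^N,\qquad Q_i=\TT^{b_i}\times(\mathbb{RP}^3)^{d_i}\times\TT^{N-b_i-3d_i}\quad(1\le i\le p). \]
We map $Q$ to $BA$ by prescribing the images of the generators of the fundamental groups. The circles of $Q_0$ go to the $1_v$ with $v\in S_0$. The first $b_i$ circles of $Q_i$ go to the $1_v$ with $v\in B_i$. Choose an injection $v\mapsto v'$ of $P_i$ into $R_i$, and send the generators of the projective spaces to the elements $1_v+1_{v'}$, for $v\in P_i$. The remaining circles go to the $1_v$ for the unused $v\in R_i$.

On the copy of $\mathbb{RP}^3$ indexed by $v$, the class $\Sq^1x_v\cdot x_{v'}$ is the cube of the generator. Also $\Sq^{d_i}x_{P_i}=\prod_{v\in P_i}\Sq^1x_v$. The class $x_{S_0}$ vanishes on every component other than $Q_0$, and $x_{R_i}$ vanishes on every component other than $Q_i$. Therefore
\begin{equation}\label{eq:Q}
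\langle x_{S_0},[Q]\rangle=1,\qquad\langle x_{B_i}\cdot\Sq^{d_i}x_{P_i}\cdot x_{R_i},[Q]\rangle=1 .
\end{equation}
By Lemma~\ref{lem:weights}(3) and the inequality $k\le\ell$, Proposition~\ref{prop:realize} applies. Let $K_q$ be the resulting $n$--knot.

\begin{Prop}\label{prop:group}
The group of $K_q$ is $\Z$, and the infinite cyclic cover of $E(K_q)$ is $(r-1)$--connected.
\end{Prop}

\begin{proof}
The element $\zeta^m$ has order $2^r-1$. By Lemmas~\ref{lem:weights}(1) and \ref{lem:digits}, $T^m$ does not have the eigenvalue $1$ on $H^i(A)$ for $0<i<r$. So Lemma~\ref{lem:acyclic} gives $(T^m-1)A=A$ and $H_i(X^m,C^m;\Z)=0$ for $i<r$. By Lemma~\ref{lem:twist}, $\pi_1(X(m))=\Z$, and the universal cover of $X(m)$ has no reduced homology in degrees less than $r$. The map $E(K_q)\to X(m)$ is $k$--connected and $k>r$, so the result follows from the Hurewicz theorem.
\end{proof}

\begin{Thm}\label{thm:last}
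Let $r\ge2$ and $n+1\ge(r+1)(3r-2)$. For every $n$--knot $L$, the knot $L\#K_q$ is non-reflexive for all sufficiently large multiples $q$ of $r$. In particular, there is a non-reflexive $n$--knot with group $\Z$ whose exterior has $(r-1)$--connected infinite cyclic cover.
\end{Thm}

\begin{proof}
Put $M=M(L\#K_q)$. This is the union of $E(L)$ and $E(K_q)$ along their boundaries. There is a map $E(L)\to D^{n+1}\times S^1$ which is the identity on the boundary, and it gives a degree one map $M\to M(K_q)$. The composite $g\colon M\to M(K_q)\to X(m)$ satisfies \eqref{eq:class}. Let $\tilde g\colon\wM\to Z$ be its lift.

\smallskip
\emph{Step 1: weight spaces.} Call the integers $\pm w_\beta$, for blocks $\beta$, and the integers $w_{B_i}+w_{P_i}$ the \emph{special} weights. They do not depend on $q$. By Lemma~\ref{lem:weights}, they are nonzero mod $2^q-1$ and are annihilated by $m$.

The mod $2$ homology of the infinite cyclic cover of $E(L)$ is finite dimensional \cite{M}, so the deck transformation has finite order on it. By the Wang sequence, the eigenvalues of $t^*$ on $H^*(E(L)^m)$ therefore have orders bounded independently of $q$. For a special weight $u$, the order of $\zeta^u$ is at least $(2^q-1)/|u|$. So for large $q$ no special weight occurs in the cohomology of $E(L)^m$, either absolute or relative to the boundary. In special weights, the cohomology groups of $\wM$ and of $M(K_q)^m$ then both restrict isomorphically to those of $E(K_q)^m$. Since $k>r+d$, Lemma~\ref{lem:cover}(1) now gives isomorphisms
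\begin{equation}\label{eq:iso}
H^j(\wM)_u\xleftarrow{\ \tilde g^*\ }H^j(Z)_u\xrightarrow{\ \psi^*\ }\HH^j_u\qquad(u\text{ special},\ j\le r+d).
\end{equation}
For $a\in H^j(\wM)$ with $j\le r+d$, and for special $u$, transport the weight $u$ component of $a$ to $\HH$ by \eqref{eq:iso}. We denote its coefficient of $\sigma$ by $a[u]\in H^{j-1}(A)_u$.

Let $\beta$ be a block, so that $2|\beta|\le\ell$. By Lemma~\ref{lem:weights}(3), a monomial in $H^*(A)$ of degree at most $|\beta|$ and weight $w_\beta$ involves every index in $\beta$. So it is a product of one class $x_{v,j}$ for each $v\in\beta$, and comparing coefficients shows that it is $x_\beta$. The same lemma shows that no monomial of degree at most $|\beta|$ has weight $-w_\beta$. We keep the name $x_\beta$ for the corresponding classes on $Z$ and $\wM$. Then
\[ H^{|\beta|}(\wM)_{w_\beta}=\F\,x_\beta\ne0,\qquad H^{|\beta|}(\wM)_{-w_\beta}=0 . \]
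By Lemma~\ref{lem:cover}(1), an identity of nonzero weight among these classes and their Steenrod squares holds on $Z$, and so on $\wM$, as soon as it holds in $H^*(A)$. Since $\Sq^1x_v=0$ for $v\in S_0$, we obtain
\begin{equation}\label{eq:rel}
\Sq^jx_{B_i}=0\ \ (j\ge1),\qquad\Sq^rx_{G_v}=0,\qquad x_{B_i}x_{P_i}=\prod_{v\in B_i}x_{G_v}.
\end{equation}

\smallskip
\emph{Step 2: the Wu class.} Suppose that $L\#K_q$ is reflexive. Lemma~\ref{lem:wu} gives a manifold $W$ and, for every block $\beta$, a class $\hat x_\beta\in H^{|\beta|}(W)$ extending $x_\beta$. By \eqref{eq:rel} we can write
\[ \Sq^j\hat x_{B_i}=\iota_!(a_{i,j}),\qquad a_{i,j}\in H^{b_i+j-1}(\wM)\qquad(1\le j\le b_i). \]
These degrees are at most $2r+1\le r+d$. The class $a_{i,2}[w_{B_i}]$ has degree $b_i$ and weight $w_{B_i}$. By Step 1 it equals $\delta_ix_{B_i}$ for some $\delta_i\in\F$.

Apply Lemma~\ref{lem:wu}(2) to $\omega=\hat x_{B_1}\cdots\hat x_{B_p}$. In $\Sq^2\omega$, the terms with two factors $\Sq^1\hat x_{B_i}$ vanish by \eqref{eq:square}. Hence
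\[ \sum_i\Bigl\langle a_{i,2}\prod_{j\ne i}x_{B_j},[\wM]\Bigr\rangle=\langle\theta x_{B_1}\cdots x_{B_p},[\wM]\rangle . \]
Since $w_{S_0}=0$, only the component of $a_{i,2}$ of weight $w_{B_i}$ contributes. Evaluating both sides by Lemma~\ref{lem:cover}(2) and \eqref{eq:Q}, we get
\begin{equation}\label{eq:delta}
\delta_1+\dots+\delta_p=1 .
\end{equation}

\smallskip
\emph{Step 3: each $\delta_i$ is zero.} Fix $i$, and write $B$, $P$, $R$, $b$, $a_j$ for $B_i$, $P_i$, $R_i$, $b_i$, $a_{i,j}$. By \eqref{eq:rel},
\[ \hat x_B\hat x_P=\prod_{v\in B}\hat x_{G_v}+\iota_!(c) \]
for a class $c$ of degree $b+d_i-1\le r+d$. Apply $\Sq^{d_i+2}$ to this equation. The product on the right has $b$ factors of degree $r$, and $d_i+2=b(r-1)+2$. So in any nonzero term of its Cartan expansion at least two factors receive $\Sq^r$. These factors lie in $\ker\iota^*$ by \eqref{eq:rel}, so every term vanishes by \eqref{eq:square}. As $\hat x_P$ has degree $d_i$, what remains is
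\[ \sum_{j=2}^{b}\iota_!\bigl(a_j\cdot\Sq^{d_i+2-j}x_P\bigr)=\iota_!\bigl(\Sq^{d_i+2}c\bigr). \]
Multiply by the classes $\hat x_\beta$ for all parts $\beta$ of $R$. The result has degree $N+2$, and we evaluate it on $[W]$. Since $w_B+w_P+w_R=0$, only the components of the $a_j$ of weight $w_B$ and the component of $c$ of weight $w_B+w_P$ contribute. Recall that $x_R$ vanishes on the components of $Q$ other than $Q_i$. So Lemma~\ref{lem:cover}(2) gives
\begin{equation}\label{eq:final}
\sum_{j=2}^{b}\bigl\langle a_j[w_B]\cdot\Sq^{d_i+2-j}x_P\cdot x_R,[Q_i]\bigr\rangle=\bigl\langle\Sq^{d_i+2}\bigl(c[w_B+w_P]\bigr)\cdot x_R,[Q_i]\bigr\rangle .
\end{equation}

Write $Q_i=\TT^b\times Q'$. The class $a_j[w_B]$ has degree $b+j-2\le2b-2$, and $3b-2\le\ell$ by \eqref{eq:ineq}. By Lemma~\ref{lem:weights}(3), its monomials involve only indices in $B$. So its restriction to $Q_i$ is pulled back from $\TT^b$, and it vanishes for $j>2$. By \eqref{eq:Q}, the left side of \eqref{eq:final} is $\delta_i$.

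On the right side, $c[w_B+w_P]$ has degree $b+d_i-2$. The class $x_R$ is pulled back from $Q'$, and the positive Steenrod squares vanish on $H^*(\TT^b)$. So only the K\"unneth component of $c[w_B+w_P]$ in $H^b(\TT^b)\otimes H^{d_i-2}(Q')$ can contribute. But $\Sq^{d_i+2}$ is zero on that component, because $d_i+2>d_i-2$. Thus $\delta_i=0$ for every $i$, which contradicts \eqref{eq:delta}.

For the last statement of the theorem, take $L$ to be the unknot and use Proposition~\ref{prop:group}.
\end{proof}

\begin{Cor}\label{cor:Z}
Let $n\ge11$ and let $L$ be any $n$--knot. There are infinitely many non-reflexive $n$--knots with the same group as $L$. If $n$ is even, they can be obtained from $L$ by twist rim surgery along a trivial curve.
\end{Cor}

\begin{proof}
Take $r=2$. By Proposition~\ref{prop:group} and van Kampen's theorem, $L\#K_q$ has the same group as $L$. For even $n$ the knot $K_q$ is a twist spin. By Step 1 above, $\zeta^{w_{B_1}}$ is an eigenvalue of the deck transformation on the cohomology of a cyclic cover of $E(L\#K_q)$, and its order tends to infinity with $q$. For any single knot these orders are bounded. So the knots $L\#K_q$ include infinitely many inequivalent ones.
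\end{proof}

\begin{Ex}
The smallest case is $r=2$ and $n=11$. We can take six blocks $B_i$ of size two. Then $Q$ consists of $\TT^{12}$ and six copies of $\TT^6\times\mathbb{RP}^3\times\mathbb{RP}^3$. The number of twists is $m=(2^q-1)/3$. So $\mu^m$ acts on every summand of $A$ as a primitive cube root of unity, and making it central kills $A$. The last relation in \eqref{eq:rel} takes the form $(x_1x_2)(x_3x_4)=(x_1x_3)(x_2x_4)$. The four bracketed classes survive the twist although their factors do not, and Step 3 applies $\Sq^4$ to this relation. For each large even $q$ we obtain two inequivalent $11$--knots in $S^{13}$ with the same exterior and with infinite cyclic group.
\end{Ex}

\end{document}
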